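\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\rr}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\New}{New}
\DeclareMathOperator{\vol}{vol}

\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\begin{document}
\title{The covariogram problem for convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matheron's covariogram problem asks for all convex bodies whose indicator functions have the same Fourier modulus as that of a given body $K$. For polytopes the answer was known in dimensions two and three, where only the translates of $K$ and $-K$ qualify. From dimension four on, further solutions are obtained by reflecting one factor of a product.

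We solve the problem for convex polytopes in every dimension: all solutions arise by reflecting factors. This remains true when non-convex polyhedra are allowed as competitors.

The proof reduces the question to a factorization problem for exponential polynomials. We show that the Fourier--Laplace transform of a polytope of dimension at least two is irreducible in this ring unless the polytope is a product.

Finally, we find all pairs of polytopes that have a given cross covariogram.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A diffraction experiment records the modulus of a Fourier transform and loses its phase. Writing $\widehat f(\xi)=\int_{\R^n}f(x)e^{ix\cdot\xi}\,dx$, one is led to the following.

\begin{problem}[Phase retrieval]
Given a compactly supported $f\in L^2(\R^n)$, describe the compactly supported $h\in L^2(\R^n)$ with $|\widehat h|=|\widehat f|$.
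\end{problem}

When the object is homogeneous, $f$ is the indicator function $\one_K$ of a set. Then $|\widehat f|^2$ is the Fourier transform of the \emph{covariogram}
\[
g_K(x)=\vol\bigl(K\cap(K+x)\bigr)=\one_K*\one_{-K}(x).
\]
We are concerned with \emph{convex bodies}, that is, compact convex sets with non-empty interior.

\begin{problem}[Covariogram problem]\label{pb:cov}
Given a convex body $K\subset\R^n$, describe the convex bodies $H$ with $g_H=g_K$.
\end{problem}

Such an $H$ is a \emph{partner} of $K$. The translates of $K$ and of $-K$ are always partners. Borrowing the vocabulary of \cite{BGJ}, we call them \emph{trivial} and call all other partners \emph{strange}.

Matheron \cite{Ma} conjectured in 1986 that planar convex bodies have no strange partners. This was proved for polygons by Nagel \cite{Na} and in general by Averkov and Bianchi \cite{AB}. Bianchi proved the same for three-dimensional polytopes \cite{B2} and, in every dimension, for sufficiently smooth bodies of positive curvature \cite{B4}. Goodey, Schneider and Weil \cite{GSW} treated most bodies in the sense of Baire, as well as simplicial polytopes $K$ such that $K$ and $-K$ are in general relative position. We refer to the survey \cite{B5} for the history, and to \cite{XX} for recent work on non-convex subsets of the line.

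Strange partners exist as soon as $n\geq4$. Write $K=K_1\oplus\cdots\oplus K_s$ when $K=K_1+\cdots+K_s$, where each $K_j$ is a convex body in a non-zero subspace $U_j$ and $\R^n=U_1\oplus\cdots\oplus U_s$. Say that $K$ is \emph{directly indecomposable} if this forces $s=1$. Every convex body is a direct sum of directly indecomposable ones. Bianchi \cite{B1} observed that the bodies
\begin{equation}\label{eq:flip}
H=a+(\eps_1K_1\oplus\cdots\oplus\eps_sK_s),\qquad a\in\R^n,\quad \eps_j=\pm1,
\end{equation}
are partners of $K$. Some of them are strange if two summands have no centre of symmetry, as for the product of two triangles. This left the following question.

\begin{question}
Is every partner of $K$ of the form \eqref{eq:flip}? In particular, does a directly indecomposable body have only trivial partners?
\end{question}

To our knowledge, it has remained open for polytopes in every dimension $n\geq4$. Our main result answers it for all polytopes. Throughout, polytopes are convex.

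\begin{thmA}
Let $K=K_1\oplus\cdots\oplus K_s$ be an $n$-dimensional polytope in $\R^n$, with directly indecomposable summands $K_j$. Let $H$ be a convex body, or a finite union of $n$-dimensional polytopes. Then $g_H=g_K$ if and only if $H$ is of the form \eqref{eq:flip}.

In particular, $K$ has only trivial partners if and only if at most one $K_j$ is not centrally symmetric.
\end{thmA}

No assumption of general position is made. For $n\leq3$, at most one summand has dimension larger than one, so we also get new proofs of the theorems of Nagel and Bianchi on polygons and three-dimensional polytopes.

Our method comes from the work of Bonami, Garrig\'os and Jaming \cite{BGJ} on the radar ambiguity problem. For Hermite signals, they turn an equality of moduli into a polynomial identity. A strange partner then forces a factorization $CD$ in which $D$ can be reflected, and generically they exclude it by examining leading coefficients. In the discrete setting, they build strange partners from Kronecker products. Factorization had earlier been used for finite sets by Rosenblatt and Seymour \cite{RS}.

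In our situation the polynomials are replaced by elements of the ring
\[
\rr=\Bigl\{\sum_{a}A_a(\xi)\,e^{a\cdot\xi}\ :\ \text{finite sums with }a\in\R^n,\ A_a\in\C(\xi_1,\ldots,\xi_n)\Bigr\},
\]
which contains the Fourier--Laplace transform $L_K(\xi)=\int_Ke^{x\cdot\xi}\,dx$ of every polytope. Leading coefficients are replaced by faces, and Kronecker products by direct sums. Theorem A is a consequence of the next statement.

\begin{thmB}
Let $K$ be an $n$-dimensional polytope in $\R^n$, $n\geq2$. Then $L_K$ is irreducible in $\rr$ if and only if $K$ is directly indecomposable.
\end{thmB}

Bianchi \cite{B4,B5} has asked for geometric conditions under which $L_K$ is irreducible as an entire function. Theorem B gives the exact condition for the algebraic version of this property, which is the one needed for Problem \ref{pb:cov}. A factorization of $L_K$ yields a Minkowski decomposition of $K$, by Ostrowski's classical remark on Newton polytopes. The difficulty is that many directly indecomposable polytopes, such as most zonotopes, have numerous Minkowski decompositions.

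The same theorem settles the \emph{cross covariogram problem} for polytopes. Here two bodies $K$, $M$ are to be recovered from $\vol(K\cap(x-M))=\one_K*\one_M(x)$. Bianchi \cite{B3} solved it for polygons, where the only exceptions to uniqueness are certain pairs of parallelograms.

\begin{thmC}
Let $K,M$ be $n$-dimensional polytopes and $K',M'$ convex bodies in $\R^n$. Then $\one_K*\one_M=\one_{K'}*\one_{M'}$ if and only if the following conditions hold:
\begin{itemize}
\item $K+M=K'+M'$ and $\vol K\,\vol M=\vol K'\,\vol M'$;
\item the directly indecomposable summands of $K$ and $M$, listed together, coincide up to order and translations with those of $K'$ and $M'$.
\end{itemize}
In particular, if $K$ is directly indecomposable, then $\{K',M'\}=\{K+a,M-a\}$ for some $a\in\R^n$.
\end{thmC}

Section \ref{sec:alg} sets up the algebraic problem and studies how a factorization behaves on faces and under projections. Section \ref{sec:sol} contains the proof of Theorem B. Theorems A and C are deduced in Section \ref{sec:part}.

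\section{The covariogram problem as an algebraic problem}\label{sec:alg}

\subsection{Stability of polytopes for the covariogram problem}

\begin{lemma}\label{lem:stable}
Let $K,M$ be $n$-dimensional polytopes and $K',M'$ convex bodies with $\one_K*\one_M=\one_{K'}*\one_{M'}$. Then $K'+M'=K+M$, and $K',M'$ are polytopes. In particular, every partner of a polytope is a polytope.
\end{lemma}

\begin{proof}
The two sums are the supports of the two convolutions. Hence the sum of the support functions of $K'$ and $M'$ is linear on each normal cone of $K+M$. Both functions are convex, so both are linear on each of these finitely many cones.
\end{proof}

\subsection{Reformulation as a factorization problem}

\begin{notation}
We write $z^a$ for $e^{a\cdot\xi}$. For $A=\sum A_az^a\in\rr$, the points $a$ with $A_a\neq0$ are the \emph{exponents} of $A$. Their convex hull is the \emph{Newton polytope} $\New(A)$.

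We call $A$ a \emph{form of degree $d$} if all its coefficients are homogeneous of degree $d$. A finite sum of forms determines its \emph{components} of each degree.
\end{notation}

The functions $z^a$ are linearly independent over $\C(\xi)$, as one sees by comparing their growth along generic real rays. Thus $\rr$ is the group algebra of $\R^n$ over $\C(\xi)$, and we may treat the $z^a$ as formal symbols. We recall three standard consequences.

\begin{itemize}
\item Finitely many elements of $\rr$ always lie in a ring $\C(\xi)[\Gamma]$, with $\Gamma\subset\R^n$ a finitely generated group. This is a ring of Laurent polynomials, so it has unique factorization. Given linearly independent vectors $u_1,\ldots,u_k$, we may enlarge $\Gamma$ so that $u_1/d,\ldots,u_k/d$ are part of a basis, for some integer $d\geq1$.
\item For $\theta\in\R^n$, let $A^\theta$ be the sum of the terms of $A$ whose exponent maximizes $a\cdot\theta$. Then $(AB)^\theta=A^\theta B^\theta$, and hence $\New(AB)=\New(A)+\New(B)$.
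\item The units of $\rr$ are the non-zero elements with a single exponent.
\end{itemize}

Let $K$ be an $n$-dimensional polytope. For a vertex $v$, let $C_v$ be the cone generated by $K-v$. Brion's formula \cite{Br,Ba} states that
\begin{equation}\label{eq:brion}
L_K=\sum_{v\text{ vertex of }K}r_v\,z^v,
\end{equation}
where $r_v=r_v^K$ is the rational function equal to $\int_{C_v}e^{x\cdot\xi}dx$ in the interior of the normal cone of $K$ at $v$. To compute it, triangulate $C_v$ by simplicial cones generated by edge vectors. A cone with generators $u_1,\ldots,u_n$ contributes
\begin{equation}\label{eq:simplicial}
\frac{|\det(u_1,\ldots,u_n)|}{\prod_j(-u_j\cdot\xi)}.
\end{equation}
Each $r_v$ is positive on an open set. So $L_K$ is a form of degree $-n$, and $\New(L_K)=K$. For a polytope of lower dimension we use the same notation, with the Lebesgue measure of its affine hull.

Since $\widehat{g_K}(\xi)=L_K(i\xi)L_{-K}(i\xi)$, two polytopes are partners exactly when
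\[
L_HL_{-H}=L_KL_{-K}.
\]
We are therefore reduced to the following problem.

\medskip
\noindent\textbf{The algebraic covariogram problem.} \emph{Given a polytope $K$, find the factorizations $L_K=AB$ in $\rr$.}
\medskip

We begin with a normalization.

\begin{lemma}\label{lem:norm}
Let $L_K=AB$. After multiplying $A$ by a rational function and $B$ by its inverse, both are forms, both are entire functions, and $A(0)B(0)\neq0$.
\end{lemma}

\begin{proof}
Let $D$ be a homogeneous common denominator of the $r_v$. Then $DL_K$ is a homogeneous polynomial in $\xi$ with coefficients in the domain $\C[\Gamma]$, so its factors in $\C[\Gamma][\xi]$ are homogeneous. By Gauss's lemma we may therefore assume that $A$ and $B$ are forms.

Their poles then lie on cones $\{g=0\}$, with $g$ an irreducible homogeneous polynomial. Each such cone is an irreducible analytic hypersurface through $0$. The meromorphic function $A$ thus has non-zero order along only finitely many of them. Dividing $A$ by suitable powers of the corresponding $g$, we make all these orders zero.

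As $L_K(0)=\vol K\neq0$, the function $L_K$ has order zero along every such cone, and therefore so has $B$. Hence $A$ and $B$ are entire, and $A(0)B(0)=L_K(0)\neq0$.
\end{proof}

Until the end of Section \ref{sec:sol}, we fix a factorization $L_K=AB$ normalized in this way. We write $-\alpha$ and $-\beta$ for the degrees of $A$ and $B$, and $P$ and $Q$ for their Newton polytopes. Thus
\[
\alpha+\beta=n,\qquad P+Q=K.
\]
A face $F$ of $K$, exposed by a vector $\theta$, is the sum of the faces $P_F$ and $Q_F$ of $P$ and $Q$ exposed by $\theta$. These do not depend on the choice of $\theta$. We write $A_F=A^\theta$ and $B_F=B^\theta$, so that
\begin{equation}\label{eq:facesum}
A_FB_F=\sum_{v\in F}r_vz^v .
\end{equation}

\begin{definition}
A face $F$ is \emph{of type $A$} if $Q_F$ is a point, and \emph{of type $B$} if $P_F$ is a point. An edge of neither type is \emph{mixed}.
\end{definition}

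\subsection{Passing to a face}

\begin{notation}
Let $F$ be a face of dimension $k$, $1\leq k\leq n-1$. Let $W$ be the linear subspace parallel to $F$, and $\pi$ the orthogonal projection onto $W^\perp$. Then $\pi F$ is a vertex of $\pi K$.

We split $\xi=\eta+\zeta$ along the complexifications of $W$ and $W^\perp$. For a rational function $r\neq0$, let $m_W(r)$ be the order of the pole of $r(\eps\eta+\zeta)$ at $\eps=0$; it is negative in case of a zero. For a non-zero element of $\rr$, let $m_W$ be the largest value of $m_W$ on its non-zero coefficients.
\end{notation}

The leading terms in $\eps$ multiply, since they belong to a domain. Hence
\[
m_W(L_K)=m_W(A)+m_W(B).
\]

\begin{lemma}\label{lem:lead}
We have $m_W(L_K)=k$. For every vertex $v$ of $F$,
\begin{equation}\label{eq:lead}
\lim_{\eps\to0}\eps^k\,r_v(\eps\eta+\zeta)=r_v^F(\eta)\;r_{\pi F}^{\pi K}(\zeta).
\end{equation}
\end{lemma}

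\begin{proof}
A simplicial cone has at most $k$ generators in $W$. So \eqref{eq:simplicial} gives $m_W(r_v)\leq k$ for every vertex $v$ of $K$.

Now let $v\in F$. The triangulation of $C_v$ induces one of its face $C_v\cap W$, which is the cone of $F$ at $v$. The cones that contribute to the limit are those containing a $k$-dimensional cone $\tau$ of the induced triangulation. For fixed $\tau$, their projections triangulate $\pi C_v$, which is the cone of $\pi K$ at $\pi F$. For each of them, the determinant in \eqref{eq:simplicial} is the product of the determinant of $\tau$ and that of the projection. Summing gives \eqref{eq:lead}.
\end{proof}

\begin{lemma}\label{lem:face}
The transform $L_F$ has a factorization whose Newton polytopes are $P_F$ and $Q_F$, up to translation.
\end{lemma}

\begin{proof}
Keep the leading terms in $\eps$ of the two factors in \eqref{eq:facesum}. By \eqref{eq:lead} we get
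\[
A'B'=r^{\pi K}_{\pi F}(\zeta)\sum_{v\in F}r_v^F(\eta)z^v,
\]
with $\New(A')\subset P_F$ and $\New(B')\subset Q_F$. These two Newton polytopes add up to $F=P_F+Q_F$, so both inclusions are equalities. It remains to give $\zeta$ a generic value and to translate the exponents into $W$.
\end{proof}

\subsection{Passing to a projection}

We keep the same notation and now restrict our functions to $W^\perp$. For $y\in\pi K$, let $\Lambda(y)$ be the $k$-dimensional volume of $K\cap\pi^{-1}(y)$. This function is continuous and piecewise polynomial on $\pi K$, and
\[
L_K(\zeta)=\int_{\pi K}\Lambda(y)\,e^{y\cdot\zeta}\,dy .
\]

\begin{lemma}\label{lem:top}
The restriction of $L_K$ to $W^\perp$ is a sum of forms of degree at most $k-n$. Its component of degree $k-n$ is
\[
\sum_{w\text{ vertex of }\pi K}\Lambda(w)\,r_w^{\pi K}z^w .
\]
\end{lemma}

\begin{proof}
Triangulate $\pi K$ so that $\Lambda$ agrees with a polynomial $\Lambda_\sigma$ on each maximal simplex $\sigma$. The integral over $\sigma$ is $\Lambda_\sigma(\partial_\zeta)L_\sigma$. Differentiating a coefficient lowers its degree. So this integral equals $\sum_a\Lambda(a)r^\sigma_az^a$, where $a$ runs over the vertices of $\sigma$, plus forms of degree less than $k-n$. Finally, $\sum_\sigma r_a^\sigma$ is the coefficient of $z^a$ in $L_{\pi K}$.
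\end{proof}

\begin{lemma}\label{lem:restr}
The following hold, and so do the statements with $A$ and $B$ exchanged.
\begin{enumerate}
\item[(i)] The restriction of $B$ to $W^\perp$ is a sum of forms of degrees between $-\beta$ and $m_W(B)-\beta$, with exponents in $\pi Q$. In particular $m_W(B)\geq0$, and the restriction is a form of degree $-\beta$ if $m_W(B)=0$.
\item[(ii)] If $F$ is of type $A$, then $m_W(B)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=m_W(B)$ and expand
\[
B_a(\eps\eta+\zeta)=\sum_{j\leq m}\eps^{-j}B_{a,j}(\eta,\zeta).
\]
The rational function $B_{a,j}$ is homogeneous of degree $j-\beta$ in $\zeta$. Fix a generic $\eta$. Since $B$ is entire, the Laurent expansion of $B(\eps\eta+\zeta)$ in $\eps$ has no negative powers, and its constant term is
\[
B(\zeta)=\sum_a\ \sum_{0\leq j\leq m}B_{a,j}(\eta,\zeta)\,\frac{(a\cdot\eta)^j}{j!}\,z^{\pi a}.
\]
This function is not identically zero, because $B(0)\neq0$. This proves (i).

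Suppose now that $Q_F=\{q\}$, and let $v=p+q$ be a vertex of $F$. Then $r_v=A_pB_q$. By Lemma \ref{lem:lead},
\[
m_W(A_p)+m_W(B_q)=k=m_W(A)+m_W(B),
\]
so $m_W(B_q)=m$. The coefficient of $\eps^{-m}$ in $B(\eps\eta+\zeta)$ is $\sum_aB_{a,m}z^{\pi a}$. The term $a=q$ is non-zero. It cannot cancel, since $Q\cap(q+W)\subset Q_F$ shows that no other exponent has the same projection. Hence $m\leq0$, which proves (ii).
\end{proof}

For a facet, the restriction is a function of one variable, and we get much more. By an \emph{exponential sum} we mean a finite sum $\sum c_je^{x_jt}$ with $c_j\in\C$ and $x_j\in\R$. Its \emph{width} is the difference between its extreme exponents. We identify $W^\perp$ with $\R$ by means of a unit normal $\nu$, and write
\[
\pi K=[w_0,w_1],\qquad L_K(t\nu)=\sum_{j\geq1}t^{-j}E_j(t),
\]
where the $E_j$ are exponential sums. By Lemma \ref{lem:top},
\begin{equation}\label{eq:E1}
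E_1(t)=\Lambda(w_1)e^{w_1t}-\Lambda(w_0)e^{w_0t}.
\end{equation}

\begin{lemma}\label{lem:facet}
Suppose that $F$ is a facet and that $m_W(B)=0$. Then $b(t)=t^\beta B(t\nu)$ is an exponential sum, and its width is the width of $Q$ in the direction $\nu$. Its zeros are simple, and they are zeros of every $E_j$. Moreover $\beta\leq1$, and if $\beta=1$ then $\Lambda(w_0)=\Lambda(w_1)$.\end{lemma}

\begin{proof}
By Lemma \ref{lem:restr}, $b$ is an exponential sum and $A(t\nu)$ is a sum of forms. Comparing components in $L_K(t\nu)=A(t\nu)\,t^{-\beta}b(t)$, we see that each $E_j$ is the product of $b$ and an exponential sum.

The function \eqref{eq:E1} is not identically zero, because $F$ lies over $w_0$ or $w_1$. It has at most two terms, so its zeros are simple, and so are those of $b$. Since $B(0)\neq0$, the order of $b$ at $0$ is $\beta$. Thus $\beta\leq1$, and $\beta=1$ implies $E_1(0)=0$.

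Finally, the exponents of the two restricted factors lie in $\pi P$ and $\pi Q$. The extreme exponents of their product are $w_0$ and $w_1$, as its growth for $t\to\pm\infty$ shows. So the Newton polytope of $b$ is all of $\pi Q$.
\end{proof}

\section{Solution of the algebraic covariogram problem}\label{sec:sol}

We treat polygons first. We then show that a mixed edge can only occur in a prism, and conclude by induction on the dimension.

We shall twice use the following observation. Let $\pi$ be the projection along an edge, with unit direction $u$. Then
\begin{equation}\label{eq:chord}
K=\{y+su\ :\ y\in\pi K,\ f(y)\leq s\leq g(y)\},
\end{equation}
with $f$ convex and $g$ concave, and $\Lambda=g-f$ is concave. If $\Lambda$ is constant, then $f$ and $g$ are affine. In that case $K$ is a \emph{prism}: it is the direct sum of a segment and an $(n-1)$-dimensional polytope.

\subsection{Polygons}

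\begin{proposition}\label{prop:polygon}
If $n=2$ and neither $A$ nor $B$ is a unit, then $K$ is a parallelogram.
\end{proposition}

\begin{proof}
Call an edge a \emph{rung} if its two neighbouring edges are parallel.

\medskip
\noindent\textbf{Step 1.} \emph{Mixed edges are rungs.}

Let $I=[v,v+u]$ be an edge that is not a rung, and let $u_1,u_2$ be the directions of its neighbours. By \eqref{eq:simplicial} and \eqref{eq:facesum}, $A_IB_I$ is a unit times
\begin{equation}\label{eq:binom}
(u_2\cdot\xi)+c\,(u_1\cdot\xi)\,z^u,\qquad c\neq0 .
\end{equation}
The two linear forms are not proportional. By Eisenstein's criterion, \eqref{eq:binom} is irreducible as a polynomial in $z^{u/d}$ for every $d\geq1$, and hence it is irreducible in $\rr$. So one of $A_I$, $B_I$ is a unit, and $I$ is not mixed. Note also that the other factor cannot have constant coefficients.

\medskip
For each edge direction $W$ we have $m_W(A)+m_W(B)=1$, and both terms are non-negative. So exactly one of them vanishes. We distinguish two cases.

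\medskip
\noindent\textbf{Step 2.} \emph{The case where the same factor, say $B$, has $m_W=0$ for all edge directions.}

Consider a complex line through $0$ that is not of the form $\{u\cdot\xi=0\}$ with $u$ an edge vector. The largest order of pole of a coefficient along this line is additive under products. It is at most $0$ for $L_K$. It is at least $0$ for $A$ and for $B$, since otherwise one of them would vanish at the origin. So it is $0$ for $B$.

The coefficients of $B$ therefore have no poles at all, and they are homogeneous polynomials. As $B(0)\neq0$, they are constants. By Step 1, every edge $I$ for which $Q_I$ is not a point is a rung. Since $Q$ is a segment or a polygon, $K$ has two parallel rungs or at least three rungs.

A triangle has no rung. The exterior angles at the two ends of a rung add up to a straight angle. So a polygon with two non-adjacent rungs is a quadrilateral, and this applies in both of our cases. In a quadrilateral with two parallel rungs, or with three rungs, both pairs of opposite sides are parallel.

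\medskip
\noindent\textbf{Step 3.} \emph{The case where each factor has $m_W=0$ for some edge direction.}

Lemma \ref{lem:facet} gives $\alpha\leq1$ and $\beta\leq1$, so $\alpha=\beta=1$. It then gives $\Lambda(w_0)=\Lambda(w_1)$ for every edge direction. If $K$ has a rung, the corresponding concave function $\Lambda$ is constant near one end of $[w_0,w_1]$. It is then constant, and $K$ is a parallelogram. We may therefore assume that no edge is mixed.

Fix an edge direction $W$ with $m_W(B)=0$, and let $b$ be as in Lemma \ref{lem:facet}. Let $x_1,\ldots,x_l$ be the projections of the vertices of $K$ that lie strictly between $w_0$ and $w_1$. At $x_j$, the slope of the piecewise affine function $\Lambda$ drops by some $\kappa_j>0$. Two integrations by parts give
\[
E_2(t)=\Lambda'(w_0)e^{w_0t}-\Lambda'(w_1)e^{w_1t}-\sum_j\kappa_je^{x_jt},
\qquad \Lambda'(w_0)-\Lambda'(w_1)=\sum_j\kappa_j .
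\]
Let $t$ be a zero of $b$. From $E_1(t)=0$ we get $e^{w_0t}=e^{w_1t}$, so $t$ is purely imaginary. Then $E_2(t)=0$ reads
\[
\sum_j\kappa_j\bigl(1-e^{(x_j-w_0)t}\bigr)=0.
\]
Taking real parts, we get $e^{x_jt}=e^{w_0t}$ for all $j$. Hence $e^{(u\cdot\nu)t}=1$ for every edge vector $u$ of $K$.

Let $\omega$ be the width of $Q$ in the direction $\nu$. An exponential sum of width $\omega$ has $\omega R/\pi+O(1)$ zeros in the disc $|t|\leq R$ (see \cite[Chapter VI]{Le}). The zeros of $b$ are simple, so
\begin{equation}\label{eq:width}
\omega\leq|u\cdot\nu|\qquad\text{for every edge vector $u$ of $K$ with }u\cdot\nu\neq0 .
\end{equation}

Suppose that $Q$ is two-dimensional. As no edge is mixed, each edge of $Q$ is a translate of an edge of $K$ of type $B$. None is parallel to $W$, for Lemma \ref{lem:restr}(ii) would then give $m_W(A)=0$. So $Q$ has a unique highest and a unique lowest vertex in the direction $\nu$. One of the two boundary arcs joining them has at least two edges. Such an edge satisfies $0<|u\cdot\nu|<\omega$, which contradicts \eqref{eq:width}.

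Thus $Q$ is a segment. By symmetry so is $P$, and $K=P+Q$ is a parallelogram.
\end{proof}

\subsection{Mixed edges}

\begin{proposition}\label{prop:mixed}
If $n\geq2$ and $K$ has a mixed edge, then $K$ is a prism.
\end{proposition}

\begin{proof}
Let $I=[v,v+\lambda u]$ be a mixed edge, with $|u|=1$ and $\lambda>0$. Let $\pi$ be the projection along $u$, and put
\[
\rho_I=-\,r_{v+\lambda u}/r_v .
\]

\medskip
\noindent\textbf{Step 1.} \emph{Over every vertex of $\pi K$ there is a translate $I'$ of $I$ that is a mixed edge of $K$, and $\rho_{I'}=\rho_I$.}

The edges of $\pi K$ at $\pi I$ are the projections of the two-dimensional faces $G$ that contain $I$. For such a face, neither $P_G$ nor $Q_G$ is a point. By Lemma \ref{lem:face} and Proposition \ref{prop:polygon}, $G$ is a parallelogram. Its summands $P_G$, $Q_G$ are possibly degenerate parallelograms with sides parallel to those of $G$. So the edge $I'=I+u'$ opposite to $I$ is mixed as well.

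Put $X=z^{\lambda u/d}$ and $Y=z^{u'/d}$, with $d$ chosen so that $X$, $Y$ are two of the variables of a Laurent ring containing $A_G$ and $B_G$. By \eqref{eq:facesum},
\[
z^{-v}A_GB_G=r_v\,(1-\rho_IX^d)+r_{v+u'}\,(1-\rho_{I'}X^d)\,Y^d .
\]
If $\rho_I\neq\rho_{I'}$, the two polynomials in $X$ are coprime and square-free. Eisenstein's criterion in the variable $Y$ then shows that the right-hand side is irreducible. But neither $A_G$ nor $B_G$ is a unit. Hence $\rho_{I'}=\rho_I$. The claim follows because the graph of $\pi K$ is connected.

\medskip
\noindent\textbf{Step 2.} \emph{The function $\Lambda$ is constant.}

Write $\rho$ for the common value of the $\rho_{I'}$, and use \eqref{eq:chord}. By Step 1, $\Lambda=\lambda$ at all vertices of $\pi K$. By concavity, $\Lambda\geq\lambda$ everywhere.

Let $w$ be a vertex of $\pi K$, and $C$ the cone of $\pi K$ at $w$. Let $f_w(y)$ and $g_w(y)$ be the derivatives of $f$ and $g$ at $w$ in the direction $y\in C$. Since $\Lambda$ is minimal at $w$, we have $g_w\geq f_w$. The cones of $K$ at the lower and upper ends $v_-,v_+$ of the edge over $w$ are $\{s\geq f_w(y)\}$ and $\{s\leq g_w(y)\}$.

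Take $\zeta$ in the interior of the normal cone of $\pi K$ at $w$. Integrating in $s$, we get
\[
r_{v_-}(\zeta+\sigma u)=-\frac1\sigma\int_Ce^{y\cdot\zeta+\sigma f_w(y)}dy,\qquad
r_{v_+}(\zeta+\sigma u)=\frac1\sigma\int_Ce^{y\cdot\zeta+\sigma g_w(y)}dy .
\]
The first formula is obtained for small $\sigma<0$ and the second for small $\sigma>0$. Both integrals are analytic near $\sigma=0$, so both formulas hold for all small $\sigma\neq0$. It follows that
\begin{equation}\label{eq:phi}
\varphi(\zeta):=\frac{\partial}{\partial\sigma}\rho(\zeta+\sigma u)\Big|_{\sigma=0}
=\frac{\int_C(g_w-f_w)(y)\,e^{y\cdot\zeta}\,dy}{\int_Ce^{y\cdot\zeta}\,dy}\ \geq0 .
\end{equation}

The rational function $\varphi$ does not depend on $w$, so it is non-negative on a dense open subset of $u^\perp$. It is also homogeneous of degree $-1$, hence odd. Therefore $\varphi=0$, and \eqref{eq:phi} gives $g_w=f_w$. Thus $\Lambda=\lambda$ in a neighbourhood of $w$ in $\pi K$. A local maximum of a concave function is global, so $\Lambda=\lambda$ everywhere and $K$ is a prism.
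\end{proof}

\subsection{The general case}

\begin{proposition}\label{prop:direct}
If $K$ has no mixed edge, then $\dim P+\dim Q=n$.
\end{proposition}

\begin{proof}
We argue by induction on $n$. There is nothing to prove if $P$ or $Q$ is a point, and this covers the case $n=1$. Assume that neither is a point. If $n=2$, then $K$ is a parallelogram by Proposition \ref{prop:polygon}. Since no edge is mixed, $P$ and $Q$ are then its two sides. Let now $n\geq3$.

\medskip
\noindent\textbf{Step 1.} \emph{Choice of a face.}

If $K$ has a facet of type $A$, then $\beta\leq1$ by Lemmas \ref{lem:restr}(ii) and \ref{lem:facet}. If it has a facet of type $B$, then $\alpha\leq1$. Since $\alpha+\beta\geq3$, these cannot both happen. Exchanging $A$ and $B$ if necessary, we assume that no facet is of type $A$.

Every edge of $P$ is of the form $P_I$ for some edge $I$ of $K$. As $I$ is not mixed, it is of type $A$. So if $F$ is a face of type $A$ of largest dimension $k$, then $1\leq k\leq n-2$. Let $W$, $\pi$, $\Lambda$ be associated with $F$.

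\medskip
\noindent\textbf{Step 2.} \emph{We have $P=P_F$.}

For a vertex $w$ of $\pi K$, let $F_w=K\cap\pi^{-1}(w)$. Call $w$ \emph{good} if the face $F_w$ is of type $A$ and $P_{F_w}=P_F$. The vertex $\pi F$ is good.

Let $w$ be good, and let $[w,w']$ be an edge of $\pi K$. The face $G$ of $K$ over this edge has dimension $k+1<n$. By the maximality of $k$, $Q_G$ is not a point. By Lemma \ref{lem:face} and the induction hypothesis,
\[
\dim P_G+\dim Q_G=k+1.
\]
Since $P_F$ is a $k$-dimensional face of $P_G$, we conclude that $P_G=P_F$ and that $Q_G$ is a segment not parallel to $W$. So $G$ is a prism over $F_w$, and $w'$ is good.

Thus all vertices of $\pi K$ are good. For generic $\theta\in W^\perp$, both the maximum and the minimum of $x\cdot\theta$ over $P$ are therefore attained on $P_F$. So $P\subset P_F+W$, and $P=P_F$.

\medskip
\noindent\textbf{Step 3.} \emph{The function $\Lambda$ is constant.}

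By Step 2, $\pi P$ is a point $p$, and $\Lambda$ takes the value $c=\vol_kP$ at every vertex of $\pi K$. By Lemma \ref{lem:restr}(i), $A(\zeta)=\psi(\zeta)z^{p}$ on $W^\perp$, with $\psi$ rational. As $A$ is entire, $\psi$ is a polynomial. Let $\psi_0$ be its homogeneous part of highest degree.

By Lemma \ref{lem:restr}, the restriction of $B$ to $W^\perp$ is a form. Compare the components of highest degree in $L_K(\zeta)=\psi(\zeta)z^pB(\zeta)$, using Lemma \ref{lem:top}. This gives
\[
c\,L_{\pi K}(\zeta)=\psi_0(\zeta)\,z^p\,B(\zeta).
\]
The left-hand side does not vanish at $0$, and $B$ is entire, so $\psi_0(0)\neq0$. Hence $\psi_0$ has degree zero and $\psi=\psi_0$. We obtain $L_K(\zeta)=cL_{\pi K}(\zeta)$, that is, $\Lambda=c$ on $\pi K$.

\medskip
Each fibre of $K$ under $\pi$ is the sum of $P$ and a fibre of $Q$. It has the same $k$-dimensional volume as $P$, so the fibre of $Q$ is a point. Thus $\pi$ is one-to-one on $Q$, and $\dim Q=n-k$.
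\end{proof}

\begin{proof}[Proof of Theorem B]
If $K=K_1\oplus K_2$, then $L_K$ is a constant multiple of $L_{K_1}L_{K_2}$, and neither factor is a unit.

Conversely, let $L_K=AB$, where neither factor is a unit. If some edge is mixed, then $K$ is a prism by Proposition \ref{prop:mixed}. Otherwise $K=P+Q$ is, up to translation, a direct sum by Proposition \ref{prop:direct}. In both cases $K$ is directly decomposable.
\end{proof}

\section{Trivial and strange partners of polytopes}\label{sec:part}

\subsection{Description of all partners}

Let $K=K_1\oplus\cdots\oplus K_s$, with directly indecomposable summands $K_j\subset U_j$. Then
\begin{equation}\label{eq:product}
L_K=\gamma\prod_jL_{K_j},
\end{equation}
where $\gamma>0$ depends only on the subspaces $U_j$. We first identify the prime factors of \eqref{eq:product}, in any ring $\C(\xi)[\Gamma]$ containing the $L_{K_j}$.

If $\dim K_j\geq2$, then $L_{K_j}$ is prime. Indeed, the factors of $L_{K_j}$ have their exponents in translates of $U_j$. Give generic values to the components of $\xi$ orthogonal to $U_j$. A proper factorization then becomes a proper factorization in the ring $\rr$ of $U_j$, which Theorem B excludes.

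If $K_j$ is a segment with edge vector $u$, then $L_{K_j}$ is a unit times $z^u-1$. Its prime factors are the $z^{u/d}-\omega$ with $\omega^d=1$, where $u/d$ is primitive in $\Gamma$.

We prove a slightly more general form of Theorem A.

\begin{proposition}\label{prop:step}
Let $h$ be a finite complex linear combination of indicator functions of $n$-dimensional polytopes. If $|\widehat h|=|\widehat{\one_K}|$, then $h=c\,\one_H$ almost everywhere, where $|c|=1$ and $H$ is of the form \eqref{eq:flip}.
\end{proposition}

\begin{proof}
The transform $L_h(\xi)=\int h(x)e^{x\cdot\xi}dx$ is a form of degree $-n$. Put $A^*(\xi)=\overline{A(-\bar\xi)}$. This is a ring involution of $\rr$, with $L_K^*=L_{-K}$ and $AA^*=|A|^2$ on $i\R^n$. So the hypothesis reads
\[
L_hL_h^*=L_KL_K^* .
\]
We work in a ring $\C(\xi)[\Gamma]$ containing all the transforms involved. Writing $\mu_p$ for the multiplicity of a prime $p$, we get
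\begin{equation}\label{eq:mult}
\mu_p(L_h)+\mu_{p^*}(L_h)=\mu_p(L_K)+\mu_{p^*}(L_K).
\end{equation}

If $p^*$ is a unit multiple of $p$, it follows that $\mu_p(L_h)=\mu_p(L_K)$. This applies to all the primes $z^{u/d}-\omega$.

The remaining primes for which \eqref{eq:mult} is non-zero come in pairs $\{L_{K_j},L_{-K_j}\}$, with $\dim K_j\geq2$. Different indices $j$ give different pairs, since the Newton polytopes span different subspaces. For such a pair the right-hand side of \eqref{eq:mult} equals $1$. So exactly one of the two primes divides $L_h$, with multiplicity one.

Consequently $L_h=c(\xi)L_H$, where $H$ is of the form \eqref{eq:flip} and $c$ is a rational function. Both transforms are forms of degree $-n$, so $c$ is homogeneous of degree $0$. It is holomorphic at the origin because $L_H(0)\neq0$. Hence $c$ is constant, and $|c|=1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
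The bodies \eqref{eq:flip} are partners of $K$ by \eqref{eq:product}. Conversely, let $g_H=g_K$. If $H$ is a convex body, it is a polytope by Lemma \ref{lem:stable}. In both cases of the theorem, Proposition \ref{prop:step} thus applies to $h=\one_H$. Since $H$ is the closure of its interior, it is of the form \eqref{eq:flip}.

Finally, project onto each $U_j$ along the other subspaces. The body \eqref{eq:flip} is a translate of $\eps K$, where $\eps=\pm1$, exactly when every $K_j$ with $\eps_j\neq\eps$ is centrally symmetric. This gives the last assertion.
\end{proof}

The criterion can often be checked on a single facet.

\begin{corollary}
A polytope of dimension at least two that has a directly indecomposable facet has only trivial partners. This is the case for every simplicial polytope.
\end{corollary}

\begin{proof}
Suppose that $K=K_1\oplus K_2$. Up to order, the given facet is $F_1+K_2$, with $F_1$ a facet of $K_1$. So $F_1$ is a point, $K_1$ is a segment, and $K_2$ is directly indecomposable. Theorem A applies.
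\end{proof}

\begin{example}
The product of two triangles in $\R^4$ has exactly one strange partner, up to translation and reflection. Cutting off one of its vertices, by a cut as small as we wish, creates a tetrahedral facet. The resulting polytope has only trivial partners.
\end{example}

\subsection{Pairs of polytopes}

\begin{proof}[Proof of Theorem C]
Suppose that the two convolutions agree. By Lemma \ref{lem:stable}, $K'$ and $M'$ are polytopes and $K+M=K'+M'$. We have $L_KL_M=L_{K'}L_{M'}$, and the value at $0$ gives the condition on volumes.

Expand both sides by \eqref{eq:product}. The primes whose Newton polytope has dimension at least two are the transforms of the summands of dimension at least two. Associated primes have the same Newton polytope up to translation. So these summands are the same on both sides.

After cancelling them, we are left with an identity
\[
\prod_i(1-z^{u_i})=\prod_i(1-z^{u'_i})
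\]
up to a unit, where $u_i$, $u_i'$ are the edge vectors of the one-dimensional summands. Choose a generic $\theta\in\R^n$, orient these vectors so that their scalar products with $\theta$ are positive, and order exponents by their scalar product with $\theta$. The lowest term is $1$ on both sides, so the unit is $1$. The next exponent is the lowest $u_i$ on the left and the lowest $u_i'$ on the right. These two vectors are thus equal. Cancelling the corresponding factor and repeating, we see that the two lists of segments coincide.

Conversely, if the lists of summands agree, then \eqref{eq:product} gives
\[
L_KL_M=c\,z^aL_{K'}L_{M'}
\]
with $c>0$ and $a\in\R^n$. The condition $K+M=K'+M'$ forces $a=0$, and the condition on volumes forces $c=1$.

If $K$ is directly indecomposable, one of $K'$, $M'$ has a translate of $K$ as a summand. As $K$ has dimension $n$, that body is equal to some $K+a$. The other one is then $M-a$, since $K+M=K'+M'$.
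\end{proof}

\section{Conclusion}

For convex polytopes, the covariogram problem and the cross covariogram problem now have complete answers in every dimension. In both, the only source of non-uniqueness is the decomposition into a direct sum. Convexity was used in three ways. It makes the Newton polytope of $L_K$ equal to $K$, it allows at most two facets with a given direction, and it makes the length of parallel chords a concave function.

Two questions are not settled here. The first is whether \eqref{eq:flip} describes all partners of an arbitrary convex body when $n\geq3$. Theorem B cannot hold for all bodies in the ring of entire functions, since the transform of a ball has infinitely many factors. A proof would have to show that factors of this kind produce no new partners.

The second is whether the transform of a directly indecomposable polytope of dimension at least two is irreducible as an entire function. We have proved this only in $\rr$. A positive answer would extend Proposition \ref{prop:step} to all compactly supported competitors, and so Theorem A to all bounded measurable sets, up to null sets.

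\begin{thebibliography}{99}

\bibitem{AB} G.~Averkov and G.~Bianchi, \emph{Confirmation of Matheron's conjecture on the covariogram of a planar convex body}, J. Eur. Math. Soc. 11 (2009), 1187--1202.

\bibitem{Ba} A.~Barvinok, \emph{Integer Points in Polyhedra}, European Mathematical Society, Z\"urich, 2008.

\bibitem{B1} G.~Bianchi, \emph{Matheron's conjecture for the covariogram problem}, J. London Math. Soc. (2) 71 (2005), 203--220.

\bibitem{B2} G.~Bianchi, \emph{The covariogram determines three-dimensional convex polytopes}, Adv. Math. 220 (2009), 1771--1808.

\bibitem{B3} G.~Bianchi, \emph{The cross covariogram of a pair of polygons determines both polygons, with a few exceptions}, Adv. in Appl. Math. 42 (2009), 519--544.

\bibitem{B4} G.~Bianchi, \emph{The covariogram and Fourier--Laplace transform in $\C^n$}, Proc. London Math. Soc. (3) 113 (2016), 1--23.

\bibitem{B5} G.~Bianchi, \emph{The covariogram problem}, in: Harmonic Analysis and Convexity, De Gruyter, Berlin, 2023.

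\bibitem{BGJ} A.~Bonami, G.~Garrig\'os and Ph.~Jaming, \emph{Discrete radar ambiguity problems}, Appl. Comput. Harmon. Anal. 23 (2007), 388--414.

\bibitem{Br} M.~Brion, \emph{Points entiers dans les poly\`edres convexes}, Ann. Sci. \'Ecole Norm. Sup. (4) 21 (1988), 653--663.

\bibitem{GSW} P.~Goodey, R.~Schneider and W.~Weil, \emph{On the determination of convex bodies by projection functions}, Bull. London Math. Soc. 29 (1997), 82--88.

\bibitem{Le} B.~Ya.~Levin, \emph{Distribution of Zeros of Entire Functions}, American Mathematical Society, Providence, 1980.

\bibitem{Ma} G.~Matheron, \emph{Le covariogramme g\'eom\'etrique des compacts convexes de $\R^2$}, technical report, Centre de G\'eostatistique, \'Ecole des Mines de Paris, 1986.

\bibitem{Na} W.~Nagel, \emph{Orientation-dependent chord length distributions characterize convex polygons}, J. Appl. Probab. 30 (1993), 730--736.

\bibitem{RS} J.~Rosenblatt and P.~D.~Seymour, \emph{The structure of homometric sets}, SIAM J. Algebraic Discrete Methods 3 (1982), 343--350.

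\bibitem{XX} Y.~Xia and Z.~Xu, \emph{Fourier phase retrieval for finite unions of intervals}, arXiv:2606.19855 (2026).

\end{thebibliography}
\end{document}
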